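# Poisson ball soups on the Brownian sphere and their connections with stable maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove a scale-invariant Poisson family of metric balls from the Brownian sphere and determine its critical intensity exactly. The vacant set contains a non-trivial connected set with positive probability if and only if the intensity is at most $49/512$. The proof rests on an exact solution of the same model on random quadrangulations. There the vacant cluster is a Boltzmann map, and below the critical intensity it can be a stable map, whose exponent is an explicit algebraic function of the intensity. In this way all the dilute stable maps studied by Bertoin, Budd, Curien and Kortchemski, and the dense ones with $\theta\ge 2/3$, are found inside an ordinary random quadrangulation.

## 1. Introduction

### 1.1 Motivation and overview

Bertoin, Budd, Curien and Kortchemski [3] singled out a family of self-similar growth-fragmentations, indexed by $\theta\in(1/2,3/2]$, which describes Markovian explorations of Boltzmann planar maps. The endpoint $\theta=3/2$ belongs to Brownian geometry. The other values come from the stable maps of Le Gall and Miermont [19], called dilute when $\theta>1$ and dense when $\theta<1$. These maps converge to the stable carpets and gaskets of Curien, Miermont and Riera [14].

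It is natural to ask how the stable geometries are related to the Brownian one. Their face weights must be tuned exactly. The usual way to produce them, through the $O(n)$ loop model [5], changes the law of the underlying surface. Bernoulli percolation leaves the surface unchanged, but gives the single exponent $\theta=2/3$ [2, 15].

In the Euclidean plane, the analogous question was answered by Sheffield and Werner [24]. A Poisson soup of Brownian loops has an explicit critical intensity, and up to that intensity its clusters produce all the simple conformal loop ensembles. Stable maps are expected to correspond to these ensembles, with $\kappa=4/\theta$. We prove a counterpart of this theorem in Brownian geometry, for the simplest soup that a metric and a measure can define, namely a Poisson family of balls.

Here is the mechanism. The probability that no ball touches the boundary of a disk is a Laplace functional of the areas found by slicing the disk at heights. For a scale-invariant soup, it is governed by the equation
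$$X''(s)=3\big(X(s)^2-c\,s^{-4}\big). \tag{1}$$
In the variable $\log s$, the function $s^2X$ solves a Fisher–KPP travelling wave equation with speed $5$. Its characteristic exponents at the unstable state are the roots of $r^2-5r+6\sqrt{1+c}$. The stable exponent $\theta$ is the ratio of these roots, and the phase transition occurs when they merge.

### 1.2 Description of the main results

**The ball soup on the Brownian sphere.** Let $Q_n$ be a uniform rooted quadrangulation with $n$ faces. With distances multiplied by $(9/(8n))^{1/4}$ and the uniform measure on vertices, $Q_n$ converges in the Gromov–Hausdorff–Prokhorov sense to the Brownian sphere $(\mathcal S,d,\mathrm{Vol})$ [17, 22, 18]. Given $\mathcal S$, sample a Poisson process of pairs $(z,s)$ with intensity $\mathrm{Vol}(\mathrm dz)\otimes4\lambda s^{-5}\mathrm ds$. Let $\mathcal V_\lambda$ be the complement of the union of the open balls with centre $z$ and radius $s$.

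**Theorem 1.1.** *If $\lambda\le 49/512$, then with positive probability $\mathcal V_\lambda$ contains a connected set with more than one point. If $\lambda>49/512$, then $\mathcal V_\lambda$ is almost surely totally disconnected.*

One cannot expect probability one in the first statement, since a single ball may cover the sphere.

**Ball soups on quadrangulations.** A *soup* is the law of a random integer $\rho\ge0$ with $P(\rho=0)>0$. We always assume that for some $c\ge0$ and $\beta\in(0,1]$,
$$P(\rho\ge h)=c\,h^{-4}+O(h^{-4-\beta}). \tag{2}$$
Each vertex $v$ of a quadrangulation receives an independent copy $\rho_v$. If $\rho_v\ge1$, then $v$ is the centre of a closed ball of radius $\rho_v$.

Vertices are properly coloured black and white, the origin being black. An edge is *vacant* if its black endpoint lies in no ball. A *cluster* is a connected component of vacant edges. Testing only one colour is invisible at large scales, and it makes the model solvable.

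Let $\mathcal Q^{(\ell)}$ be the set of rooted quadrangulations with a general boundary of length $2\ell$. Write $n(Q)$ for the number of inner faces and $|Q|$ for the number of vertices. Set
$$Z^{(\ell)}=\sum_{Q\in\mathcal Q^{(\ell)}}12^{-n(Q)}\,P(\text{all boundary edges of $Q$ are vacant}).$$
Let $\mathbb P^{(\ell)}$ be the corresponding probability measure on configurations, and let $\mathcal C$ be the cluster of the root edge. We write $\mathbb P_n$ for the law of the soup on $Q_n$.

The phase of a soup is read from a recursion. Put $p_h=1-P(\rho\ge\max(h,1))$, $\Delta x_h=x_{h-1}-2x_h+x_{h+1}$, and
$$f_h(x)=\frac{3p_h}{1-x}-3-3x=\frac{3(x^2-1+p_h)}{1-x}. \tag{3}$$
A *regular pair* consists of sequences $x^*_h\le0$ and $\psi^*_h>0$, $h\ge0$, such that
$$\Delta x^*_h=f_h(x^*_h),\quad \Delta\psi^*_h=f_h'(x^*_h)\psi^*_h\quad(h\ge1),\qquad \psi^*_0=1,\qquad \sum_{h}\frac1{\psi_h^*\psi^*_{h+1}}=\infty .$$
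We shall see that there is at most one regular pair. When it exists, set $\chi=3p_0(1-x_0^*)^{-2}-\psi_1^*$. The soup is *dilute* if $\chi>0$, *dense* if $\chi=0$, and *subcritical* if $\chi<0$ or there is no regular pair. Finally, define
$$c_*=\frac{49}{576},\qquad D=\sqrt{25-24\sqrt{1+c}},\qquad \theta(c)=\frac{5+D}{5-D}\qquad(0\le c\le c_*).$$
Thus $\theta(c)$ decreases from $3/2$ to $1$.

**Theorem 1.2.** *Under $\mathbb P^{(\ell)}$, the cluster $\mathcal C$ is a bipartite Boltzmann map, with admissible weights $\mathbf q$ that do not depend on $\ell$. Moreover:*

1. *If $c>c_*$, the soup is subcritical.*
2. *If $c\le c_*$ and the integer $r$ is large enough, the soup given by $P(\rho\ge h)=c(h+r)^{-4}$, $h\ge1$, is dilute. It can be made dense by adding balls of radius one.*
3. *We have $Z^{(\ell)}\sim C\zeta_c^{\ell}\,\ell^{-1-\vartheta}$ for some $C,\zeta_c>0$. Here $\vartheta=1/2$ for a subcritical soup. When $c<c_*$, $\vartheta=\theta(c)$ for a dilute soup and $\vartheta=1/\theta(c)$ for a dense soup.*
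4. *For a subcritical soup, all clusters of $Q_n$ have $O(\log n)$ vertices with probability tending to one. For a dilute or dense soup, $\limsup_n\mathbb P_n(\mathrm{Sep})>0$. Here $\mathrm{Sep}$ is the event that some cluster separates three distinct uniform vertices, meaning that no two of them are interior to the same face of that cluster.*

For example, suppose that each vertex carries a ball of radius one with probability $\mathsf p<1/3$. Then $x^*=(-3\mathsf p,0,0,\dots)$ and $\psi^*_h=(1-3\mathsf p)^{-1}$ for $h\ge1$. So $\chi$ has the sign of $1-9\mathsf p$, and the transition occurs at $\mathsf p=1/9$.

**Stable maps inside quadrangulations.** The two exponents in Theorem 1.2(3) are the solutions in $[2/3,3/2]$ of
$$c=\frac{625\,\vartheta^2}{36\,(1+\vartheta)^4}-1 .$$
The symmetry $\vartheta\leftrightarrow1/\vartheta$ is the duality $\kappa\leftrightarrow16/\kappa$. The dilute phase is defined by a strict inequality, so it requires no exact tuning.

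**Corollary 1.3.** *Consider a dilute soup with $0<c<c_*$, or a dense soup with $0\le c<c_*$, and put $\alpha=\vartheta+1/2$.*

1. *Sample a rooted quadrangulation of the sphere with weight $12^{-n(Q)}$ and condition on $|\mathcal C|=n$. Then $\mathcal C$, with its own graph distance multiplied by a constant times $n^{-1/(2\alpha)}$, converges in the Gromov–Hausdorff–Prokhorov sense. The limit is the $\alpha$-stable carpet (dilute case) or gasket (dense case) of [14]. Every $\alpha\in[7/6,2)\setminus\{3/2\}$ occurs.*
2. *Under $\mathbb P^{(\ell)}$, the variable $\ell^{-\alpha}|\mathcal C|$ converges in law to a constant multiple of the intrinsic area of the growth-fragmentation with cumulant function $\kappa_\vartheta$ of [3].*

**Earlier work.** To our knowledge, ball soups on Brownian geometry have not been solved before. For scale-invariant Poisson models in Euclidean space, Broman and Camia [8] proved that connected sets survive at the critical intensity, without identifying it.

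Several ideas are borrowed. Viewing a cluster as a Boltzmann map comes from [19, 5, 2]. The three regimes of a simply generated tree were related to percolation in [13]. Labelled trees that record distances to a boundary appear in [9, 18], and our recursion is an inhomogeneous version of the one in [6]. Exponents given by a ratio of two roots are familiar from killed branching processes [1, 21] and from [3, Lemma 2.3].

Below, $C$ and $\epsilon$ denote positive constants that may change from line to line, and $\nabla x_h=x_{h+1}-x_h$.

## 2. Vacant clusters and labelled trees

We compute $Z^{(\ell)}$ in two ways, first from the cluster and then from distances to the boundary. It is useful to give each vertex an extra weight $t\in(0,1]$. We then set
$$p_h=t\big(1-P(\rho\ge\max(h,1))\big)$$
and keep the notation (3). Unless stated otherwise, $t=1$ from Section 3 on.

### 2.1 The vacant cluster is a Boltzmann map

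**Proposition 2.1.** *There are power series $\tilde q_k$ in $t$, with nonnegative coefficients, with the following property. For each rooted bipartite map $\mathfrak m$ of perimeter $2\ell$, the configurations with vacant boundary and $\mathcal C=\mathfrak m$ have total weight*
$$p_0^{|\mathfrak m|}\prod_{f}\tilde q_{\deg(f)/2},$$
*the product being over the faces other than the root face. The same holds for quadrangulations of the sphere, with the product over all faces.*

*Proof.* A quadrangulation containing $\mathfrak m$ is obtained in a unique way by filling each face of $\mathfrak m$ with a quadrangulation having a simple boundary and at least one inner face. We claim that $\mathcal C=\mathfrak m$ if and only if no vertex of $\mathfrak m$ is a centre and each filling satisfies the following conditions, for its own graph distance:

- (a) no inner edge is incident to a black boundary vertex;
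- (b) no ball centred at an inner vertex contains a black boundary vertex;
- (c) each black inner vertex adjacent to the boundary lies in a ball centred at an inner vertex.

Every vertex of $\mathfrak m$ is within distance one of a black vertex of $\mathfrak m$. So the absence of centres on $\mathfrak m$ is necessary, and so are (a) and (b).

Under (b), a path of length at most $\rho_v$ from an inner vertex $v$ can reach the boundary of the filling only at a white vertex and at step $\rho_v$. Hence balls do not leave their filling, and the edges of $\mathfrak m$ are vacant. Given (a), condition (c) says exactly that no other vacant edge touches $\mathfrak m$. This proves the claim. Let $\tilde q_k$ be the total weight of the fillings of a $2k$-gon satisfying (a)–(c), without the weights of the boundary vertices. ∎

By Euler's formula, $\mathcal C$ is a Boltzmann map with weights $q_k=p_0^{k-1}\tilde q_k$. Let $W^{(\ell)}(u)$ be the sum of the weights in Proposition 2.1, with $p_0$ replaced by a variable $u$. Put
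$$\mathsf b_k=\binom{2k-1}{k},\qquad U(R)=R-\sum_{k\ge1}\mathsf b_k\tilde q_kR^k .$$
The Bouttier–Di Francesco–Guitter bijection [7] (see also [12] and [3, Sec. 6.1]) gives
$$\partial_uW^{(\ell)}(u)=\binom{2\ell}{\ell}R(u)^\ell, \tag{4}$$
where $R(u)$ is the smallest nonnegative solution of $U(R)=u$, and is infinite if there is none.

By Tutte's formula, the number of rooted quadrangulations with $n$ faces is of order $12^nn^{-5/2}$. Doubling the root edge identifies them with elements of $\mathcal Q^{(1)}$. Since $|\mathcal C|\le|Q|$, we get $R_c:=R(p_0)<\infty$, so $\mathbf q$ is admissible. With $\zeta_c=4R_c$ and $Z^{(0)}=p_0$, we obtain
$$Z^{(\ell)}=\binom{2\ell}{\ell}\int_0^{p_0}R(u)^\ell\,\mathrm du,\qquad Y(\zeta):=\sum_{\ell\ge0}Z^{(\ell)}\zeta^{-\ell-1}=\frac1{4\sqrt\zeta}\int_0^{\zeta_c}\frac{U'(s/4)}{\sqrt{\zeta-s}}\,\mathrm ds. \tag{5}$$

### 2.2 Slicing at heights from the boundary

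Let $h(v)$ be the distance from $v$ to the set of black boundary vertices. The boundary is vacant if and only if no ball meets this set. Hence
$$Z^{(\ell)}=\sum_{Q\in\mathcal Q^{(\ell)}}12^{-n(Q)}\prod_vp_{h(v)} .$$

A *labelled tree* is a plane tree with nonnegative integer labels that differ by at most one along edges. For $h\ge1$ and $B>0$, let $\Phi_h(B)$ be the total weight of the labelled trees with root label $h$ in which all vertices labelled $0$ are leaves. Each edge has weight $1/12$, each vertex labelled $j\ge1$ has weight $p_j$, and each vertex labelled $0$ has weight $B$.

With $\Phi_0=B$, these series form the minimal nonnegative solution of
$$\Phi_h=p_h+\tfrac1{12}\Phi_h(\Phi_{h-1}+\Phi_h+\Phi_{h+1}),\qquad h\ge1. \tag{6}$$
In a finite positive solution, every term is at most $12$, and the term of index $h\ge1$ is at least $p_h$. The constant $2$ is a supersolution, so $\Phi_h(2)\le2$. The series $\Phi_h$, $h\ge1$, therefore have a common radius of convergence $B_c\in[2,12]$, at which they are finite.

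Stopping the trees at label $H$ instead of $0$ defines a series $\Phi^{[H]}$ with nonnegative coefficients, such that
$$\Phi_{H+1}=\Phi^{[H]}(\Phi_H),\qquad \Phi^{[H]}(2)\le2. \tag{7}$$

**Proposition 2.2.** *Let $\Theta(B)=12p_0/B+\Phi_1(B)$ for $0<B\le B_c$. Then $\zeta_c=\min\Theta$. For $\zeta\ge\zeta_c$, the number $12Y(\zeta)$ is the smallest solution of $\Theta(B)=\zeta$.*

*Proof.* Add a vertex in the root face of $Q$ and join it to the $\ell$ black corners. This is a bijection onto the rooted quadrangulations of the sphere whose origin has degree $\ell$ and in which no face has two corners at the origin.

Apply the Cori–Vauquelin–Schaeffer bijection [10] and subtract one from the labels. We obtain the labelled trees with root label $0$, no edge labelled $0$–$0$, and exactly $\ell$ edges labelled $0$–$1$. The label of $v$ is $h(v)$, and the remaining edges correspond to the inner faces of $Q$.

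Give weight $1/\zeta$ to the $0$–$1$ edges. The total weight of these trees is then $\zeta Y$. Decomposing at the vertices labelled $0$ gives $\zeta Y=p_0+Y\,\Phi_1(12Y)$. So $12Y$ is the minimal solution of $B=\zeta^{-1}(12p_0+B\Phi_1(B))$, and it is finite exactly when $\zeta\ge\min\Theta$. ∎

Write $\Phi_h(B)=2(1-x_h(B))$. Then (6) becomes
$$\Delta x_h=f_h(x_h). \tag{8}$$
By a *solution* we mean a sequence $(x_h)_{h\ge0}$ with $x_h<1$ that satisfies (8) for $h\ge1$. Every solution has $x_h\ge-5$, and $x_h\le1-p_0/2$ for $h\ge1$.

Define $x_{-1}$ by imposing (8) at $h=0$. For $x=x(B)$, put $\psi_h=\partial x_h/\partial x_0$. Thus $\psi_h=\Phi_h'(B)>0$ for $h\ge0$, and direct substitution gives
$$\Theta(B)=8+2(x_0+x_{-1}),\qquad \Theta'(B)=-(\psi_0+\psi_{-1}),\qquad \Delta\psi_h=f'_h(x_h)\psi_h\quad(h\ge0). \tag{9}$$

The function $\Theta$ is strictly convex. If $\Theta'(B_f)=0$ for some $B_f<B_c$, we say that there is a *fold*, and we call $(x,\psi)$ at $B_f$ the *fold pair*. It satisfies $\psi_0=1$ and $\psi_{-1}=-1$. Since $12p_0/B_f\le\zeta_c\le\Theta(2)\le8$, it also satisfies
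$$x_0+x_{-1}\le0,\qquad 1-x_0\ge 3p_0/4. \tag{10}$$

## 3. The phase diagram

In this section we show that the subcritical soups are those with a fold, and we prove parts 1 and 2 of Theorem 1.2.

### 3.1 Two preliminary estimates

The first estimate uses the test function method of [23].

**Lemma 3.1.** *Let $t\le1$, and let $x$ be a solution. Suppose that $1-p_h\le KH^{-4}$ for all $h\ge H/2$. Then*
$$|x_h|\le CH^{-2},\qquad|\nabla x_h|\le CH^{-3}\qquad(h\ge H),$$
*where $C$ depends only on $K$ and on a lower bound for $p_0$.*

*Proof.* We may assume that $H$ is large. For $j\ge H/2$,
$$\tfrac12x_j^2-CH^{-4}\le\Delta x_j\le Cx_j^2 .$$
Take a smooth $\phi\ge0$ supported in $[-\frac12,\frac12]$ and equal to $1$ on $[-\frac14,\frac14]$. Put $w_j=\phi((j-h)/H)^4$, so that $|\Delta w_j|\le CH^{-2}\sqrt{w_j}+CH^{-4}$. Summation by parts and the Cauchy–Schwarz inequality give
$$\sum w_jx_j^2\le CH^{-3/2}\Big(\sum w_jx_j^2\Big)^{1/2}+CH^{-3}.$$
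So on the window $|j-h|\le H/4$, both $\sum x_j^2$ and $\sum|\Delta x_j|$ are at most $CH^{-3}$.

The increments therefore vary by at most $CH^{-3}$ on this window. Each third of the window contains a point where $|x_j|\le CH^{-2}$. Both bounds follow. ∎

When $t=1$, assumption (2) thus gives $|x_h|\le Ch^{-2}$ and $|\nabla x_h|\le Ch^{-3}$, uniformly over all solutions. From now on, put $y=1-\sqrt{1+c}$.

**Lemma 3.2.** *Let $X\le0$ solve (1) on $[1,\infty)$, with $X=O(s^{-2})$ and $X'=O(s^{-3})$. Suppose that $\Psi''=6X\Psi$ has a positive solution on $(1,\infty)$. Then $c\le c_*$ and $X(s)=ys^{-2}$.*

*Proof.* Integrating twice gives
$$X(s)=3\int_s^\infty(v-s)X(v)^2\,\mathrm dv-\frac c{2s^2}. \tag{11}$$
Hence $|X|\le c/(2s^2)$. The function $\Psi$ is positive and concave, hence nondecreasing, so
$$6\int_s^\infty|X|\le\frac{\Psi'(s)}{\Psi(s)}\le\frac1{s-1}.$$
It follows that $\int_s^\infty X^2\le(c+o(1))/(12s^3)$. Then (11) gives $X\le-(3c/8+o(1))s^{-2}$, and the last display forces $c\le4/9$.

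The function $ys^{-2}$ also solves (11), and $|y|\le c/2$. Subtracting the two equations gives $\sup|s^2X-y|\le\frac c2\sup|s^2X-y|$, so $X=ys^{-2}$. The Euler equation $\Psi''=6ys^{-2}\Psi$ has a positive solution near infinity only if $1+24y\ge0$, that is, only if $c\le c_*$. ∎

### 3.2 Regular pairs

Let $x^*\le0$ be a solution, and let $\psi$ be a positive solution of the linearized equation around $x^*$. Since $f_h'(x^*_h)\le0$, the sequence $\psi$ is concave. Hence $0\le\nabla\psi_h\le\psi_h/h$.

If $\sum1/(\psi_i\psi_{i+1})$ converges, then $\psi_h\sum_{i\ge h}1/(\psi_i\psi_{i+1})$ is another positive solution, for which the series diverges. So $x^*$ is part of a regular pair.

Let $x$ be any solution, and put $\delta=x-x^*$. Then
$$\Delta\delta_h-f'_h(x_h^*)\delta_h=N_h:=\frac{3p_h\,\delta_h^2}{(1-x_h^*)^2(1-x_h)}\ge0 .$$
The Wronskian $J_h=\psi_{h+1}\delta_h-\psi_h\delta_{h+1}$ satisfies $J_{h-1}-J_h=\psi_hN_h$. By Lemma 3.1, both $J_h$ and $\delta_h/\psi_h$ tend to zero. Therefore
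$$J_h=\sum_{j>h}\psi_jN_j,\qquad \frac{\delta_h}{\psi_h}=\sum_{i\ge h}\frac{J_i}{\psi_i\psi_{i+1}}. \tag{12}$$

**Lemma 3.3.** *If a regular pair exists, it equals $(x(B_c),\psi(B_c))$, and $\Theta'(B_c)=-\chi$.*

*Proof.* Put $B^*=2(1-x_0^*)$. By minimality, $\Phi(B^*)$ is finite. Apply (12) with $\psi=\psi^*$ to $x=x(B)$, for any $B\le B_c$. It shows that $\delta_0\ge0$, with equality only if $\delta\equiv0$. Hence $B_c=B^*$ and $x(B_c)=x^*$.

By (12), the ratio $\delta_h/(\delta_0\psi^*_h)$ is nonincreasing in $h$. Letting $B\uparrow B_c$, we see that $\psi_h(B_c)/\psi_h^*$ is finite, positive and nonincreasing. Its increments are a constant multiple of $1/(\psi^*_h\psi^*_{h+1})$, which is not summable. So the ratio is constant, and equal to $1$. Finally, $\psi^*_0+\psi^*_{-1}=\chi$, and we use (9). ∎

**Proposition 3.4.** *When $t=1$, there is a fold if and only if the soup is subcritical. If there is no fold, then $c\le c_*$ and $x^*_h=yh^{-2}+O(h^{-2-\beta})$. When $t<1$, there is always a fold.*

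*Proof.* For a dilute or dense soup at $t=1$, Lemma 3.3 gives $\Theta'(B_c)\le0$, so there is no fold.

Conversely, let $t\le1$ and suppose that there is no fold. Then $\Phi_1'(B_c)<\infty$. Differentiating (6) shows that every $\Phi'_h(B_c)$ is finite. We claim that $x^*:=x(B_c)$ is nonpositive.

We have $x_0^*\le0$ because $B_c\ge2$. Suppose that $\Phi_H(B_c)<2$ for some $H\ge1$. By (7), the series $\Phi^{[H]}$ is analytic at $\Phi_H(B_c)$. So (6) and (7) form a finite analytic system $\boldsymbol\Phi=\mathbf F(B,\boldsymbol\Phi)$ for $(\Phi_1,\dots,\Phi_H)$.

At $B_c$, its Jacobian $M$ is nonnegative and irreducible, and $\boldsymbol\Phi'=M\boldsymbol\Phi'+\partial_B\mathbf F$. Here $\boldsymbol\Phi'>0$, and $\partial_B\mathbf F$ is nonnegative and nonzero. By the Perron–Frobenius theorem, $M$ has spectral radius less than one. The implicit function theorem then continues $\Phi_1$ analytically past $B_c$. This contradicts Pringsheim's theorem and proves the claim.

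If $t<1$, then $\psi(B_c)$ is a positive sequence with $\Delta\psi_h\le-3(1-t)\psi_h$, which is impossible. If $t=1$, a regular pair exists, and Lemma 3.3 gives $\chi\ge0$. So the soup is not subcritical.

It remains to find the asymptotics of $x^*$. By Lemma 3.1 and concavity, the functions $H^2x^*_{\lfloor Hs\rfloor}$ and $\psi^*_{\lfloor Hs\rfloor}/\psi^*_H$ have subsequential limits as $H\to\infty$. These limits satisfy the assumptions of Lemma 3.2. Hence $c\le c_*$ and $H^2x^*_H\to y$.

Now $x^*_h=\sum_{j>h}(j-h)f_j(x^*_j)$. Comparing with (11), the quantity $e_h=\sup_{j\ge h}|j^2x^*_j-y|$ satisfies
$$e_h\le(|y|+o(1))e_h+Ch^{-\beta}.$$
Since $|y|\le1/24$, we get $e_h=O(h^{-\beta})$. ∎

This proves Theorem 1.2(1).

### 3.3 Construction of dilute and dense soups

*Proof of Theorem 1.2(2).* Let $c\le c_*$. For $j_0$ large, the map
$$\xi\longmapsto\Big(\sum_{i>j}(i-j)\frac{3(\xi_i^2-ci^{-4})}{1-\xi_i}\Big)_{j\ge j_0}$$
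is a contraction of the set $\{|\xi_j-yj^{-2}|\le j^{-5/2}\}$, for the norm $\sup j^{5/2}|\xi_j|$. This follows from the estimate just used. The fixed point $\xi$ is nonpositive for $j_0$ large, and it vanishes if $c=0$.

The linearized equation around $\xi$ has potential $6yj^{-2}+O(j^{-5/2})$, with $6y\ge-1/4$. The sequence $\phi_j=\sqrt{j\log j}$ satisfies
$$\frac{\Delta\phi_j}{\phi_j}=-\frac1{4j^2}-\frac1{4j^2\log^2j}+O(j^{-4}).$$
It is therefore a positive supersolution for large $j$. By Sturm comparison, the linearized equation has a positive solution $\psi$ for large $j$. We may choose it so that $\sum1/(\psi_j\psi_{j+1})=\infty$.

For $r$ large, $(\xi_{h+r},\psi_{h+r}/\psi_r)_{h\ge0}$ is a regular pair for the soup $c(h+r)^{-4}$. Concavity gives $\psi_{r+1}/\psi_r\to1$, so $\chi\to2$. The soup is dilute for $r$ large.

Now decrease $p_0=p_1$ and keep the other $p_h$ fixed. Keep the terms of index $h\ge1$ of the pair, and recompute $x_0^*$ and $\psi_0^*$ from the equations at $h=1$. Both decrease continuously, and $\psi^*_0$ reaches zero while $p_0>0$. The quantity $3p_0\psi_0^*(1-x_0^*)^{-2}-\psi_1^*$ starts positive and is negative when $\psi^*_0=0$. At its zero, the soup is dense. ∎

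## 4. Critical exponents

We now prove Theorem 1.2(3), the first half of Theorem 1.2(4), and Corollary 1.3.

### 4.1 The subcritical phase

Let $t\le1$, and suppose that there is a fold. Since $\Theta''(B_f)>0$, Proposition 2.2 gives
$$Y(\zeta)=A_1(\zeta)-\sqrt{\zeta-\zeta_c}\,A_2(\zeta),\qquad A_2(\zeta_c)=\big(72\,\Theta''(B_f)\big)^{-1/2},$$
with $A_1$ and $A_2$ analytic near $\zeta_c$.

**Lemma 4.1.** *Suppose that $\sqrt\zeta A_2(\zeta)=\sum_ja_j(\zeta_c-\zeta)^j$ converges for $|\zeta-\zeta_c|<\eta$, where $\eta<\zeta_c$. Then $U$ has radius of convergence at least $R_c+\eta/4$, and*
$$U'(s/4)=\frac4{\sqrt\pi}\sum_{j\ge0}\frac{\Gamma(j+3/2)}{j!}\,a_j(\zeta_c-s)^j\qquad(|s-\zeta_c|<\eta).$$
*In particular, $U'(R_c)^2=\zeta_c/(18\,\Theta''(B_f))$.*

*Proof.* Take the imaginary part of $\sqrt\zeta\,Y(\zeta)$ on the lower side of the cut in (5). For real $\zeta$ slightly smaller than $\zeta_c$, this gives
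$$\frac14\int_\zeta^{\zeta_c}\frac{U'(s/4)}{\sqrt{s-\zeta}}\,\mathrm ds=\sum_ja_j(\zeta_c-\zeta)^{j+1/2}.$$
Inverting this Abel transform term by term gives the formula to the left of $\zeta_c$. The series $R-U(R)$ has nonnegative coefficients, so Pringsheim's theorem gives the rest. ∎

Now let $t=1$. Since $U'(R_c)>0$, formula (5) yields $Z^{(\ell)}\sim C\zeta_c^\ell\ell^{-3/2}$. Moreover, $R'(u)<\infty$ for some $u>p_0$.

Let $L$ be the largest number of vertices of a cluster. Re-rooting at a uniform edge gives $\mathbb P_n(L\ge k)\le\frac{2n}{k-1}\mathbb P_n(|\mathcal C|\ge k)$. By (4), $\partial_u^2W^{(1)}=2R'$. Together with Tutte's estimate, this shows that for $p_0<u\le2$ and $k\ge2$,
$$\sum_nn^{-7/2}\,\mathbb P_n(L\ge k)\le Ck^{-3}(p_0/u)^kR'(u), \tag{13}$$
with an absolute constant $C$. Taking $k$ to be a large multiple of $\log n$ proves the first half of Theorem 1.2(4).

### 4.2 The dilute and dense phases

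Suppose that $c<c_*$ and that there is no fold. Put $\sigma=(1-D)/2\in[0,1/2)$, so that $\sigma(\sigma-1)=6y$.

By Proposition 3.4, the potential $V_h^*=f_h'(x^*_h)$ differs by $O(h^{-2-\beta})$ from $\Delta\phi_h/\phi_h$, where $\phi_h=(h+1)^\sigma$. The equation
$$w_h=1+\sum_{i\ge h}\frac1{\phi_i\phi_{i+1}}\sum_{j>i}\phi_j^2\Big(V^*_j-\frac{\Delta\phi_j}{\phi_j}\Big)w_j$$
has a kernel of total mass $O(h^{-\beta})$. It therefore has a solution tending to $1$, and $\phi w$ solves the linearized equation for large $h$. As $2\sigma<1$, the series $\sum1/(\phi_iw_i\phi_{i+1}w_{i+1})$ diverges. This property determines an eventually positive solution up to a factor. Hence
$$\psi^*_h\sim Ah^\sigma\qquad\text{for some }A>0 .$$

For $B<B_c$, use the notation of (12) with $x=x(B)$ and $\psi=\psi^*$. Put $a=\delta_0=(B_c-B)/2$.

**Lemma 4.2.** *As $a\downarrow0$, we have $J_0\sim Ca^{\theta(c)}$.*

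*Proof.* Put $\tau=a^{-1/(2+\sigma)}$ and
$$\varphi_a(v)=\frac{\delta_{\lfloor\tau v\rfloor}}{a\,\psi^*_{\lfloor\tau v\rfloor}}.$$
By (12) and Lemma 3.1, $\varphi_a$ is nonincreasing and $0\le\varphi_a(v)\le\min(1,Cv^{-2-\sigma})$. Also, $N_j/\delta_j^2$ is bounded and tends to $3$ as $j\to\infty$, uniformly in $a$.

Let $\varphi$ be a subsequential limit given by Helly's theorem. Dominated convergence in (12) gives
$$\varphi(v)=3A\int_v^\infty v_1^{-2\sigma}\int_{v_1}^\infty v_2^{3\sigma}\varphi(v_2)^2\,\mathrm dv_2\,\mathrm dv_1 .$$
Applied at $h=0$, it also shows that the right-hand side equals $1$ at $v=0$. So
$$(v^{2\sigma}\varphi')'=3Av^{3\sigma}\varphi^2,\qquad\varphi(0+)=1,\qquad\varphi(\infty)=0 .$$
The difference of two nonnegative solutions cannot have a positive maximum. Hence $\varphi$ is unique and $\varphi_a\to\varphi$. Dominated convergence now gives
$$J_0\sim3A^3a^2\tau^{1+3\sigma}\int_0^\infty v^{3\sigma}\varphi(v)^2\,\mathrm dv .$$
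The exponent of $a$ is $(3-\sigma)/(2+\sigma)=\theta(c)$. ∎

*Proof of Theorem 1.2(3).* The subcritical case was treated in Section 4.1. In the other cases, put $\zeta=\Theta(B)=6p_0/(1-x_0)+2(1-x_1)$. Since $\delta_1=\psi_1^*a-J_0$, we get
$$\zeta-\zeta_c=2\chi a+2J_0+O(a^2),\qquad Y(\zeta_c)-Y(\zeta)=a/6 .$$
Note that $1<\theta(c)<2$.

If $\chi>0$, Lemma 4.2 gives, with $C_1,C_2>0$,
$$Y(\zeta)=Y(\zeta_c)-C_1(\zeta-\zeta_c)+(C_2+o(1))(\zeta-\zeta_c)^{\theta(c)} .$$
If $\chi=0$, it gives $Y(\zeta_c)-Y(\zeta)\sim C(\zeta-\zeta_c)^{1/\theta(c)}$.

In both cases, the Tauberian theorem [4, Theorem 8.1.6] yields $\sum_{k\ge\ell}Z^{(k)}\zeta_c^{-k}\sim C\ell^{-\vartheta}$. By (5), the sequence $Z^{(\ell)}\zeta_c^{-\ell}$ is nonincreasing. The monotone density theorem completes the proof. ∎

### 4.3 Stable maps

*Proof of Corollary 1.3.* By (5) and Theorem 1.2(3), $\int_0^{p_0}(R(u)/R_c)^\ell\,\mathrm du\sim C\ell^{-\alpha}$. Karamata's theorem gives
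$$p_0-U(R_cz)\sim C(1-z)^\alpha\qquad(z\uparrow1). \tag{14}$$
Put $g_{\mathbf q}(z)=1+\sum\mathsf b_kq_kz^k$. Its smallest fixed point is $z_{\mathbf q}=R_c/p_0$, and (14) reads
$$g_{\mathbf q}(z_{\mathbf q}z)-z_{\mathbf q}z\sim C(1-z)^\alpha .$$
This is the non-genericity assumption of [14]. Under it, [14, Theorem 1.1] states the convergence in part 1 for $\mathbf q$-Boltzmann maps conditioned to have $n$ vertices. By Proposition 2.1, this is the conditional law of $\mathcal C$. The range of $\alpha$ follows from Theorem 1.2(2).

For part 2, formula (4) gives
$$\mathbb E^{(\ell)}\big[z^{|\mathcal C|}\big]=\int_0^{p_0z}R(u)^\ell\,\mathrm du\Big/\int_0^{p_0}R(u)^\ell\,\mathrm du .$$
Take $z=\exp(-s\ell^{-\alpha})$. By (14) and dominated convergence, the limit is proportional to $\int_s^\infty\exp(-Cv^{1/\alpha})\,\mathrm dv$. This is the Laplace transform of a positive $1/\alpha$-stable variable biased by its inverse. Up to scale, it is the law of the intrinsic area found in [3, Corollary 6.7]. ∎

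**Remark 4.3.** Theorem 1.2(3) says that $\mathbf q$ has type $1+\vartheta$ in the sense of [12, 16]. The results of these works on dual distances therefore apply to the dual of the vacant cluster. The slicing theorem [3, Theorem 6.8] is stated under pointwise asymptotics for $q_k$, which we do not prove. We also do not compute the asymptotics of $Z^{(\ell)}$ for dilute and dense soups with $c=c_*$. The arguments below do cover $c=c_*$.

## 5. Macroscopic clusters

We prove the two estimates needed for Theorem 1.1. The first completes the proof of Theorem 1.2. The second is a uniform version of Section 4.1.

### 5.1 A three-point formula

Let $t<1$, and let a dot denote the derivative $t\partial_t$. Let $T(t)$ be the total weight of the rooted quadrangulations of the sphere, with their balls and an ordered triple of distinct vertices separated by some cluster. In this sum, each weight is divided by twice the number of edges. By Tutte's estimate,
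$$T(t)\le C\sum_nn^{-1/2}t^n\,\mathbb P_n(\mathrm{Sep}). \tag{15}$$

**Proposition 5.1.** *If $(x,\psi)$ is the fold pair at $t<1$, then*
$$T(t)=\frac{\big(\sum_{h\ge0}\dot f_h(x_h)\,\psi_h\big)^3}{18\sum_{h\ge0}f_h''(x_h)\,\psi_h^3}-p_0^2 .$$

*Proof.* At most one cluster separates a given triple. Indeed, two distinct clusters each lie inside a face of the other, and these two faces cover the sphere. One of them then contains two of the three vertices.

Let $F$ be the generating function of rooted bipartite maps with at least one edge, with weight $u$ per vertex and $\tilde q_k$ per face of degree $2k$. Again each weight is divided by twice the number of edges. Put $\tilde q_0=u$, $\mathsf b_0=1$ and $\partial_k=\partial/\partial\tilde q_k$.

Each marked vertex is either a vertex of the separating cluster or an inner vertex of a filling, and the marked fillings are distinct. Proposition 2.1 and re-rooting therefore give, at $u=p_0$,
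$$T=\sum_{i,j,k\ge0}\dot{\tilde q}_i\dot{\tilde q}_j\dot{\tilde q}_k\,\partial_i\partial_j\partial_kF .$$

The third derivatives of $F$ are classical (see [11]), and we recall their computation. For $k\ge1$, we have $\partial_kF=W^{(k)}/(2k)$, so (4) gives $\partial_0\partial_kF=\mathsf b_kR^k/k$. Also $\partial_jR=\mathsf b_jR^jR'$ for $j\ge0$. Integration gives
$$\partial_j\partial_kF=\frac{\mathsf b_j\mathsf b_kR^{j+k}}{j+k}\quad(j+k>0),\qquad\partial_0^2F=\log(R/u).$$
Hence
$$\partial_i\partial_j\partial_kF=\mathsf b_i\mathsf b_j\mathsf b_kR^{i+j+k-1}R'-u^{-1}\mathbf 1_{\{i=j=k=0\}}.$$
Since $\dot R_c=R'\sum_k\dot{\tilde q}_k\mathsf b_kR_c^k$, Lemma 4.1 yields
$$T+p_0^2=\frac{\dot R_c^3\,U'(R_c)^2}{R_c}=\frac{\dot\zeta_c^{\,3}}{288\,\Theta''(B_f)}. \tag{16}$$

It remains to compute the two derivatives. By Hölder's inequality, the set of $(\log B,\log t)$ where $\Phi_1$ is finite is convex. It contains the point $B=2$, $t=1$. As $B_f<B_c$, the series are therefore finite, and bounded by $12$, at some $B'>B_f$ and $t'>t$.

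So all derivatives of $x_h$ in $B$ and $t$ are bounded uniformly in $h$. A tree counted by $\psi_h$ has at least $h$ vertices with a positive label, so $\psi_h\le C(t/t')^h$.

For any bounded sequence $w$ with $w_0=0$, summation by parts now gives
$$\sum_{h\ge0}\psi_h\big(\Delta w_h-f_h'(x_h)w_h\big)=w_{-1}.$$
Apply this to $w=\dot x$, with $x_0$ fixed, and to $w=\partial^2x/\partial x_0^2$. Using (9) and $\Theta'(B_f)=0$, we obtain
$$\dot\zeta_c=2\sum_{h\ge0}\dot f_h\psi_h,\qquad\Theta''(B_f)=\frac12\sum_{h\ge0}f_h''\psi_h^3 .$$
Substituting in (16) completes the proof. ∎

### 5.2 Existence of separating clusters

*End of the proof of Theorem 1.2(4).* Consider a dilute or dense soup, with regular pair $(x^*,\psi^*)$ and potential $V^*_h\le0$ at $t=1$. Take $t=1-\tau^{-4}$, with $\tau$ a large integer. Let $(x,\psi)$ be the fold pair, and put $V_h=f'_h(x_h)$ and $M=\max_{h\ge0}\psi_h$. We shall show that
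$$\sum_{h\ge0}\psi_h\ge\epsilon\tau M. \tag{17}$$
This is enough. By (10), we have $\dot f_h\ge\epsilon$ and $f''_h\le C$. Proposition 5.1 then gives $T(t)\ge\epsilon\tau^2=\epsilon(1-t)^{-1/2}$ for large $\tau$. By (15), $\mathbb P_n(\mathrm{Sep})$ cannot tend to zero.

*Step 1: a lower bound on the potential.* Put $\delta=x-x^*$ and $J_h=\psi^*_{h+1}\delta_h-\psi^*_h\delta_{h+1}$. Lemma 3.1 gives $|\delta_h|\le C\tau^{-2}$ and $|\nabla\delta_h|\le C\tau^{-3}$ for $h\ge\tau$. In particular, $|J_\tau|\le C\tau^{-3}\psi^*_\tau$.

By convexity of $f_h$, we have $\Delta\delta_h\ge V^*_h\delta_h-C\tau^{-4}$. So $J_{h-1}-J_h\ge-C\tau^{-4}\psi^*_h$, and $J_h\ge-C\tau^{-3}\psi^*_\tau$ for all $h\le\tau$. Summing the increments of $\delta/\psi^*$ gives, for $h\le\tau$,
$$\delta_h\ge-C\tau^{-2}-C\tau^{-3}g_\tau,\qquad\text{where}\quad g_j=\psi_h^*\psi_j^*\sum_{i=h}^{j-1}\frac1{\psi_i^*\psi_{i+1}^*}.$$
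For $j\ge h$, the sequence $g_j$ is a nonnegative solution of the linearized equation, with $g_h=0$ and $g_{h+1}=1$. It is concave, so $g_\tau\le\tau$. Thus $\delta_h\ge-C\tau^{-2}$ for all $h\ge0$, and consequently
$$V_h\ge V_h^*-C\tau^{-2}\quad(h\ge0),\qquad V_h\ge-C\tau^{-2}\quad(h\ge\tau).$$

*Step 2: $\psi$ cannot decrease quickly.* Put $I_h=\psi^*_h\psi_{h+1}-\psi^*_{h+1}\psi_h$. Then $I_{-1}=\chi\ge0$, and
$$I_h-I_{h-1}=(V_h-V^*_h)\psi_h\psi^*_h\ge-C\tau^{-2}M\psi^*_h .$$
Since $\psi^*$ is nondecreasing, we get $\psi^*_h\nabla\psi_h\ge I_h\ge-C\tau^{-2}M(h+1)\psi^*_h$. So $\nabla\psi_h\ge-CM/\tau$ for $h\le2\tau$.

Let $h_0$ be a point where $\psi$ is maximal. If $h_0\le\tau$, this bound holds on $[h_0,h_0+\tau]$. If $h_0>\tau$, the same bound on this interval follows from $\nabla\psi_{h_0-1}\ge0$ and $\Delta\psi_h\ge-C\tau^{-2}M$. In both cases $\psi\ge M/2$ on $[h_0,h_0+\epsilon\tau]$, which proves (17). ∎

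### 5.3 A uniform bound above the critical intensity

**Proposition 5.2.** *Fix $c>c_*$, and consider the soups $P(\rho\ge h)=c(h+r)^{-4}$, $h\ge1$. There are $\epsilon,C>0$ such that $R'(p_0+\epsilon r^{-4})\le Cr^2$ for all large $r$.*

*Proof.* It suffices to find such constants along a subsequence of any given sequence $r\to\infty$.

*Step 1: the limit of the fold pair.* We first note that any solution with $x_0\le Cr^{-2}$ satisfies
$$|x_h|\le Cr^{-2},\qquad|\nabla x_h|\le Cr^{-3}\qquad(h\ge0). \tag{18}$$
For $h\ge r$, this is Lemma 3.1. On $[0,r]$, the sequence $x_h+Cr^{-4}h^2$ is convex, so it lies above its tangent at $r$ and below its chord. This bounds $|x_h|$, hence $|\Delta x_h|$ by (8), and hence $|\nabla x_h|$.

For the fold pair, the tangent bound extends to $h=-1$. So (10) gives $x_0\le Cr^{-2}$, and (18) applies. Along a subsequence,
$$r^2x_{\lfloor r(s-1)\rfloor}\to X(s),\qquad\frac{\psi_{\lfloor r(s-1)\rfloor}}{2r}\to\Psi(s),$$
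locally uniformly on $[1,\infty)$, together with their rescaled first differences. Here $X$ solves (1), and $\Psi''=6X\Psi$ with $\Psi(1)=0$ and $\Psi'(1)=1$.

The function $\Psi$ is nonnegative, hence positive on $(1,\infty)$. Since $c>c_*$, Lemmas 3.1 and 3.2 give some $S>1$ with $\omega_0:=X(S)>0$. Put $H=\lfloor r(S-1)\rfloor$.

*Step 2: a complex parametrization.* Near the fold, use $\omega=r^2x_H$ as the parameter in place of $B$. By (7),
$$G_r(\omega):=r^3\nabla x_H=r^3\Big(1-\tfrac12\Phi^{[H]}(2-2\omega r^{-2})\Big)-r\omega .$$
Applying (18) to the system shifted by $H$ shows that $G_r$ is uniformly bounded on $[0,2\omega_0]$. It is concave there.

Since $\Phi^{[H]}$ has nonnegative coefficients, $|G_r''|$ is decreasing on this interval. So $|G_r''(\omega_0/2)|$ is bounded, by a second difference over $[0,\omega_0/2]$. For the same reason, $|G''_r(\omega)|\le|G_r''(\omega_0/2)|$ for complex $\omega$ with $|\omega-\omega_0|\le\omega_0/4$.

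Thus $G_r$ is uniformly bounded on this disk. By Montel's theorem, we may assume that $G_r$ converges to a holomorphic function $G$, with $G''(\omega_0)\le0$.

Run (8) backwards from $H$. This is a discretization of (1) with step $1/r$. Let $X(s;\omega)$ solve (1) with $X(S;\omega)=\omega$ and $X'(S;\omega)=G(\omega)$. Gronwall's lemma shows that, uniformly on a fixed disk around $\omega_0$,
$$r^2(\Theta-8)\to4X(1;\omega),\qquad r^3(x_0-x_{-1})\to X'(1;\omega). \tag{19}$$
All these functions are holomorphic in $\omega$.

*Step 3: the fold is uniformly non-degenerate.* The fold parameter tends to $\omega_0$. So at $\omega_0$ we have $\partial_\omega X(1)=0$, and therefore $\partial_\omega X=\Psi/\Psi(S)$. In particular, $\partial_\omega X'(1)>0$.

The function $\Xi=\partial_\omega^2X$ satisfies
$$\Xi''=6X\Xi+6(\partial_\omega X)^2,\qquad\Xi(S)=0,\qquad\Xi'(S)\le0 .$$
Integrating against $\Psi$ gives
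$$\Xi(1)=6\int_1^S\Psi\,(\partial_\omega X)^2-\Psi(S)\,\Xi'(S)>0 .$$
Hence the relation $z^2=r^2(\Theta-\zeta_c)$ defines holomorphic changes of variable $\omega\leftrightarrow z$, on disks of fixed size, which converge as $r\to\infty$. Now
$$Y=\frac{1-x_0}6=\frac16-\frac{\Theta-8}{24}-\frac{x_0-x_{-1}}{12}.$$
The part of $Y$ that is odd in $z$ comes from the last term. By (19),
$$A_2(\zeta)=r^{-2}\mathcal A_r\big(r^2(\zeta-\zeta_c)\big),$$
where the functions $\mathcal A_r$ are holomorphic and uniformly bounded on a fixed disk, and $\mathcal A_r(0)\ge\epsilon$.

By Lemma 4.1 and Cauchy's estimates, $U'\ge\epsilon r^{-2}$ on $[R_c,R_c+\epsilon r^{-2}]$. Inverting $U$ gives the result, with a smaller $\epsilon$. ∎

## 6. Applications to the Brownian sphere

We use two known properties of $\mathcal S$. It is homeomorphic to the $2$-sphere [20]. Its volume has no atoms, and there is a random $\xi>0$ such that
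$$\mathrm{Vol}(B(z,s))\ge\xi s^{17/4}\qquad(z\in\mathcal S,\ s\le1). \tag{20}$$
The bound (20) holds because $\mathrm{Vol}$ is the image of Lebesgue measure under a map $[0,1]\to\mathcal S$ that is onto and Hölder continuous of every order below $1/4$ (see [17, 22]).

Put $a_n=(9/(8n))^{1/4}$ and $c=8\lambda/9$. Then $c\le c_*$ exactly when $\lambda\le49/512$. Consider the soup $c(h+r)^{-4}$ on $Q_n$, along a sequence for which $ra_n\to\eta'\ge0$. The expected number of balls with rescaled radius at least $s$ tends to $\lambda(s+\eta')^{-4}$.

So the centres and rescaled radii converge in law, jointly with $a_nQ_n$, to the continuum soup in which all radii are reduced by $\eta'$. Balls whose radius becomes nonpositive are removed. By Skorokhod's theorem, we may embed all the spaces in one compact metric space so that the spaces, measures, balls and marked points converge almost surely.

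In this coupling, a continuous path in $\mathcal S$ can be approximated by paths in $Q_n$. To do so, approximate finitely many closely spaced points of the path and join them by geodesics.

*Proof of Theorem 1.1.* **The case $\lambda\le49/512$.** Fix $r$ so that the soup is dilute. Then $\eta'=0$. By Theorem 1.2(4) and Fatou's lemma, with positive probability $\mathrm{Sep}$ occurs for infinitely many $n$.

On this event, extract a Hausdorff limit $K$ of the separating clusters. The set $K$ is connected. Every vertex of a cluster is within distance one of a vertex lying in no ball, so $K\subset\mathcal V_\lambda$.

Suppose that $K$ is a single point. The three marked points are distinct in the limit, so two of them lie outside $K$. They can be joined by a path in $\mathcal S\setminus K$. An approximating path in $Q_n$ avoids the cluster, so these two marks are interior to the same face. This contradicts separation. Hence $K$ has more than one point.

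**The case $\lambda>49/512$.** Fix $\delta>0$. Let $E_\delta$ be the event that $\xi\ge\delta$ and that $\mathcal V_\lambda$ contains a connected set $K$ of diameter at least $\delta$. It suffices to show that $P(E_\delta)=0$.

Take $\eta>0$ small, and put $r=\lfloor\eta n^{1/4}\rfloor$ and $k=\lceil\eta^{7/2}n\rceil$. By (13) and Proposition 5.2, for each large $n$ there is $n'\in[n,2n]$ such that
$$\mathbb P_{n'}(L\ge k)\le Cn^{5/2}r^2k^{-3}e^{-\epsilon k/r^4}\le C\eta^{-17/2}e^{-\epsilon\eta^{-1/2}}, \tag{21}$$
where $C$ and $\epsilon$ do not depend on $\eta$. Pass to a subsequence along which $ra_{n'}\to\eta'\in[\eta/2,2\eta]$.

On $E_\delta$, the set $K$ is at distance at least $\eta'$ from each of the finitely many reduced balls. So for large $n$, no vertex of $Q_{n'}$ within rescaled distance $\eta'/2$ of $K$ lies in a ball. Since $K$ is connected, the vertices within distance $\eta'/4$ of $K$ all belong to one cluster.

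The $\eta'/5$-neighbourhood of $K$ contains at least $\epsilon\delta/\eta$ disjoint balls of radius $\eta'/5$. By (20), its volume is at least $\epsilon\delta^2\eta^{13/4}$, which exceeds $2\eta^{7/2}$ when $\eta$ is small. Hence $L\ge k$ for all large $n$ on the event $E_\delta$.

By Fatou's lemma, $P(E_\delta)$ is at most the right-hand side of (21). Letting $\eta\to0$ completes the proof. ∎
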